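\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{step}{Step}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Br}{Br}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\tG}{\tilde{\mathbf{G}}}
\newcommand{\tM}{\tilde{\mathbf{M}}}

\title{Controlled and $S_4$-free $2$-blocks up to Morita equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
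We classify up to basic Morita equivalence the $2$-blocks of finite groups whose fusion systems do not involve $S_4$. These include all controlled $2$-blocks, and so all blocks whose defect group is a resistant $2$-group. Each is equivalent to a block of maximal defect of a group assembled from the model of its fusion system, groups of Lie rank one in characteristic two, and $J_1$. The main tool is a Jordan decomposition for blocks of arbitrary finite groups, valid at every prime. As a consequence, Brauer's $k(B)$ conjecture and the Eaton--Moret\'o conjecture hold for all controlled $2$-blocks.
\end{abstract}

\section{Introduction}

Fix a prime $p$ and a $p$-modular system $(K,\cO,k)$, with $k$ algebraically closed and $K$ large enough for the groups that occur. Donovan's conjecture asserts that the blocks with a given defect group lie in finitely many Morita equivalence classes. A proof has been announced in~\cite{OA}, which we do not use. Finiteness does not say what the classes are, and these have been found one family of defect groups at a time. For $p=2$, abelian defect groups of rank at most four are treated in~\cite{EL}, and abelian defect groups with inertial quotient of prime order in~\cite{ZZ}. Eaton~\cite{Ea} treats the Suzuki $2$-groups, using An's description of the controlled blocks of quasisimple groups. Gautam~\cite{Ga} treats controlled blocks with $2$-generated defect groups.

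All of these blocks are \emph{controlled}: the defect group is normal in the fusion system. Here we classify all controlled $2$-blocks, with no condition on the defect group. The argument applies to the larger class of \emph{$S_4$-free} blocks, those whose fusion system does not induce $S_3$ on any Klein four section of the defect group.

A Morita equivalence is \emph{basic} if it is given by a bimodule with endopermutation source. The \emph{Bender groups} are $SL_2(2^n)$ and $PSU_3(2^n)$ for $n\geq 2$, and ${}^2B_2(2^{2n+1})$ for $n\geq 1$. A finite group $X$ has \emph{characteristic $2$} if $C_X(O_2(X))\leq O_2(X)$. A \emph{model} of a fusion system $\cF$ on a $2$-group is a group of characteristic $2$ with fusion system $\cF$. It is unique when it exists~\cite[Theorem III.5.10]{AKO}.

\begin{theorem}\label{main}
Let $B$ be an $S_4$-free $2$-block of a finite group, with defect group $P$ and fusion system $\cF$. Then $B$ is basic Morita equivalent over $\cO$ to a block of maximal defect of a finite group $G$ with Sylow $2$-subgroup $P$ such that:
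\begin{enumerate}[(i)]
\item $O_{2'}(G)$ is cyclic and contained in $Z(G)\cap[G,G]$;
\item each component of $G$, modulo its centre, is a Bender group or $J_1$;
\item $Q=O_2(\cF)$ is a Sylow $2$-subgroup of $F^*(G)$, $G=E(G)N_G(Q)$, and $N_G(Q)/O_{2'}(G)$ is the model of $\cF$.
\end{enumerate}
The equivalence preserves the fusion system and the K\"ulshammer--Puig class, and $|G|$ is bounded in terms of $|P|$.
\end{theorem}

So $G$ is obtained from an odd central extension of the model by enlarging certain subnormal subgroups, each the Sylow normalizer of a cover of a Bender group or of $J_1$, to that cover. We do not claim that different groups $G$ always give inequivalent blocks. For controlled blocks the theorem reads as follows.

\begin{corollary}\label{controlled}
Every controlled $2$-block with defect group $P$ and inertial quotient $E$ is basic Morita equivalent to a block of maximal defect of a group $G$ such that:
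\begin{enumerate}[(i)]
\item $N_G(P)=P\rtimes\hat E$, where $\hat E$ is a central extension of $E$ by a cyclic group of odd order;
\item $O^{2'}(G)$ is a central product of a $2$-group and quasisimple covers of Bender groups and of $J_1$.
\end{enumerate}
\end{corollary}

This applies to every block whose defect group is resistant, that is, normal in each saturated fusion system on it. Examples are the abelian groups, the Suzuki $2$-groups and the extraspecial groups other than $D_8$ (see~\cite{Ea,St}).

The main ingredient holds for all blocks and all primes. Let $L$ be a quasisimple quotient of $\bG^F$, where $\bG$ is simple and simply connected in characteristic different from $p$. Call a block of $L$ \emph{isolated} if it lies in a series $\mathcal E_p(\bG^F,s)$ with $C^\circ_{\bG^*}(s)$ in no proper Levi subgroup of $\bG^*$.

\begin{theorem}\label{jordan}
Let $p$ be any prime. Every $p$-block of a finite group is basic Morita equivalent to a reduced block (see Section~\ref{free}) of a finite group $G$ which covers an isolated block of each component of $G$ of the form $L$ above.
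\end{theorem}

The Jordan decomposition for the groups $\bG^F$ themselves is due to Bonnaf\'e, Dat and Rouquier~\cite{BR,BDR}. Ruhstorfer~\cite{Ru} made it equivariant for certain groups of automorphisms, and we take from him the use of restriction of scalars. The additional point here is that the obstruction to full equivariance vanishes on a Sylow $p$-subgroup, so that a central $p'$-extension absorbs it.

Section~\ref{free} collects facts on $S_4$-free blocks and normal subgroups. Theorem~\ref{jordan} is proved in Section~\ref{jd}. Section~\ref{qs} treats quasisimple groups, using the classification of finite simple groups. Section~\ref{proofs} contains the proof of Theorem~\ref{main}, with extraspecial defect groups as an illustration. Section~\ref{chars} gives the consequences for irreducible characters.

\section{$S_4$-free blocks and normal subgroups}\label{free}

We refer to~\cite{AKO,Li} for subpairs and fusion systems. Let $(P,e_P)$ be a maximal $B$-subpair, and write $(R,e_R)$ for the subpair it contains with $R\leq P$. Basic Morita equivalence preserves $P$, the fusion system $\cF$ and the K\"ulshammer--Puig class; see~\cite[Section 9.10]{Li} and~\cite[Section 3]{Ea}.

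Let $p=2$. We say that $\cF$, or $B$, \emph{involves $S_4$} if there are $R_0\lhd R\leq P$ with $R/R_0\cong C_2\times C_2$ such that the stabilizer of $R_0$ in $\Aut_\cF(R)$ induces $S_3$ on $R/R_0$. Otherwise it is \emph{$S_4$-free}. We use the following facts freely.
\begin{itemize}
\item Controlled blocks are $S_4$-free, since each $\Aut_\cF(R)$ has a normal Sylow $2$-subgroup.
\item Being $S_4$-free passes to subsystems, so to the blocks $e_R$, and to quotients by central subgroups.
\item If some $\Aut_\cF(R)$ contains $S_3$, then $\cF$ involves $S_4$, since the natural module for $S_3$ is a composition factor of $R/\Phi(R)$.
\item A non-nilpotent fusion system on a nonabelian dihedral or semidihedral group involves $S_4$.
\item If the fusion system of a group is $S_4$-free, then the group has no section $S_4$, by the Frattini argument.
\end{itemize}

\begin{lemma}\label{char2}
Let $B$ be a $2$-block of $G$ and let $Z\leq Z(G)$ have odd order. If $C_{G/Z}(Z(P))$ has characteristic $2$, then $P$ is a Sylow subgroup of $G$ and $\cF=\cF_P(G)$.
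\end{lemma}

\begin{proof}
Let $Z(P)\leq R\leq P$. Then $C_G(R)/Z$ is the centralizer of a $2$-subgroup in a group of characteristic $2$, so it has characteristic $2$. Hence $C_G(R)$ has just one block over each character of $Z$. So $e_R$ has maximal defect and is fixed by $N_G(R)$. For $R=P$ this shows that $P$ is a Sylow subgroup of $N_G(P)$, and so of $G$. Alperin's fusion theorem gives the rest.
\end{proof}

Let $N\lhd G$ and let $c$ be a block of $N$ covered by $B$. After conjugation we may choose a maximal $c$-subpair $(Q,f_Q)$, with $Q=P\cap N$, such that $e_R$ covers $f_R$ for all $R\leq Q$. Write $\cF_c$ for its fusion system.

Let $(R,f)$ be a self-centralizing $c$-subpair, and let $V$ be the unique simple $kC_N(R)f$-module. Take $n\in N_N(R,f)$, and an automorphism $a$ of $N$ that centralizes $R$ and fixes $f$. Both stabilize $V$, so they have intertwining operators $s_n,s_a\in GL(V)$. The commutator $[n,a]$ lies in $C_N(R)$, and $[s_n,s_a]$ is a scalar multiple of its action on $V$. Call this scalar $\pi(n,a)$. It is multiplicative in each variable. It is $1$ if $n\in RC_N(R)$, if $a$ is inner, or if $f$ is principal.

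\begin{lemma}\label{normal}
\begin{enumerate}[(a)]
\item If $\pi(n,a)=1$ for all $a\in C_G(R,f)$, then $n$ fixes every block of $C_G(R,f)$, and of $C_G(R)$, that covers $f$.
\item If $c$ is principal, then $\cF_c\subseteq\cF$.
\item If $p=2$ and $B$ is $S_4$-free, then $c$ is $S_4$-free.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $k[C_G(R,f)/Z(R)]f\cong\End_k(V)\otimes\Lambda$, where $\Lambda$ is spanned by the elements $s_a^{-1}a$. Conjugation by $n$ multiplies $s_a^{-1}a$ by $\pi(n,a)^{\pm1}$. So $n$ fixes the centre of this algebra, whose primitive idempotents correspond to the blocks in question.

(b) This follows from (a) and Alperin's fusion theorem.

(c) Suppose that $\cF_c$ induces $S_3$ on $R/R_0$. We may take $R$ fully centralized. Then $R_1=RC_Q(R)$ is centric, and every $\cF_c$-automorphism of $R$ extends to $R_1$. So this $S_3$ is generated by the images of $2$-elements $n\in N_N(R_1,f_{R_1})$. As $k^\times$ has no element of order $2$, we have $\pi(n,-)=1$. By (a) these elements fix $e_{R_1}$, so $\cF$ involves $S_4$.
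\end{proof}

Now let $p$ be arbitrary. Following~\cite{AE,Ea}, the block $B$ of $G$ is \emph{reduced} if:
\begin{enumerate}
\item[(R1)] $B$ covers a unique block of each normal subgroup;
\item[(R2)] if $B$ covers a nilpotent block of $N\lhd G$, then $N\leq O_p(G)Z(G)$, and $O_{p'}(N)$ is cyclic and contained in $[G,G]$.
\end{enumerate}
Call $(G,B)$ \emph{minimal} if $([G:O_{p'}(Z(G))],|G|)$ is lexicographically least among all blocks basic Morita equivalent to $B$. A minimal pair is reduced, because the Fong--Reynolds and K\"ulshammer--Puig reductions used in~\cite[Proposition 6.1]{AE} lower this pair of integers. For a minimal pair $O_{p'}(G)$ is central and acts faithfully on $B$, we have $F^*(G)=O_p(G)Z(G)E(G)$, and the block covered in each component is not nilpotent.

\section{Jordan decomposition for arbitrary finite groups}\label{jd}

In this section $p$ is any prime. Theorem~\ref{jordan} is a consequence of the following.

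\begin{proposition}\label{isolated}
Let $(G,B)$ be minimal. Let $L$ be a component of $G$ which is a quotient of $\bG_1^{F_1}$, with $\bG_1$ simple and simply connected in characteristic different from $p$. Then the block of $L$ covered by $B$ is isolated.
\end{proposition}

Let $N$ be the product of the $m$ conjugates of $L$, and $c$ the block of $N$ covered by $B$. Write $N=\hat N/Z_0$ with $\hat N=(\bG_1^{F_1})^m$. The action of $G$ on $N$ lifts to $\hat N$ and preserves $Z_0$.

We first make all automorphisms algebraic. Write $F_1=F_0^n\gamma$, where $\gamma$ is a graph automorphism commuting with $F_0$. Here $F_0$ is the special isogeny if $\bG_1$ has one, and otherwise the Frobenius map over the prime field. On $\bG_1^n$ put
$$\tau(g_1,\ldots,g_n)=(\gamma(g_n),g_1,\ldots,g_{n-1}),\qquad F=F_0\tau.$$
Then $(\bG_1^n)^F\cong\bG_1^{F_1}$, and $\tau$ acts on this group as $F_0^{-1}$. Let $\bG$ be the product of $m$ copies of $\bG_1^n$, so that $\bG^F=\hat N$. By~\cite[Theorem 2.5.1]{GLS}, $\Aut(\hat N)$ is the group $\Aut(\bG,F)$ of algebraic automorphisms of $\bG$ commuting with $F$. Lusztig series and Levi subgroups correspond under restriction of scalars. Fix a regular embedding $\bG\leq\tG$.

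Let $s$ be a semisimple $p'$-element of the dual group. Let $\bM\leq\bG$ be dual to the smallest Levi subgroup containing $C^\circ_{\bG^*}(s)$, and let $e_s\in Z(\cO\bM^F)$ be the idempotent of its series. Put $\tM=\bM Z(\tG)$, and let $A_0$ be the image of $\tM^F$ in $\Aut(\bG,F)$. For a parabolic subgroup $\bP$ with Levi complement $\bM$, let $Y_\bP$ be the Deligne--Lusztig variety and $U_\bP=H_c^{\dim Y_\bP}(Y_\bP,\cO)e_s$.

Automorphisms of $(\bG,F)$ that stabilize $\bM$ and $\bP$ act on $Y_\bP$. In particular $U_\bP$ is a module for $\hat N\rtimes A_0$. The right action of $x\in\bM^F$ is that of the element $x\cdot\mathrm{ad}(x)^{-1}$. We use three results.

\begin{enumerate}
\item[(J1)] \cite[Section 11]{BR}. The $e_s$-part of the cohomology of $Y_\bP$, over $\cO$ or $k$, lies in degree $\dim Y_\bP$, and $U_\bP$ is projective over $\cO\hat N$. Put $\tilde U=\cO\tG^F\otimes_{\cO\hat N}U_\bP$. For each block $b$ of $\tM^F$ with $be_s=b$, the bimodule $\tilde Ub$ gives a Morita equivalence between $b$ and a block $\beta(b)$ of $\tG^F$. The map $\beta$ is a bijection on each series of $\tM^F$, and commutes with tensoring by linear characters of $\tG^F/\hat N$.
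\item[(J2)] \cite[Theorems 1.3 and 7.2]{BDR}. For two parabolic subgroups $\bP$, $\bP'$ with Levi complement $\bM$, we have $U_\bP\cong U_{\bP'}$. The isomorphism is a composite of maps induced by morphisms between Deligne--Lusztig varieties attached to $\bP$, $\bP'$ and their images under $F$. So it commutes with every automorphism of $(\bG,F)$ that stabilizes $\bM$, $e_s$, $\bP$ and $\bP'$.
\item[(J3)] \cite[Sections 3.A and 4]{BDR}. Let $A_1\leq\Aut(\bG,F)$ stabilize $\bM$, $e_s$ and $\bP$. A $p$-subgroup of $\hat N\rtimes A_1$ with a fixed point on $Y_\bP$ is $\hat N$-conjugate into $A_1$. For a $p$-subgroup $R\leq A_1$, the fixed points $Y_\bP^R$ form the Deligne--Lusztig variety of $\bP^R$ in $\bG^R$. Moreover $\Br_R(e_s)$ is a sum of idempotents of series whose connected centralizers again lie in the dual Levi subgroup. Hence $H^i_c(Y_\bP^R,k)\Br_R(e_s)=0$ for $i\neq\dim Y_\bP^R$.
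\end{enumerate}

Centralizers of semisimple elements in $\tG^*$ are connected. So (J1) and (J2) give:
\begin{enumerate}
\item[($*$)] $\beta(b)=\beta(b')$ if and only if the pairs $(\bM,b)$ and $(\bM',b')$ are $\tG^F$-conjugate. The stabilizer of $(\bM,b)$ in $\tG^F$ is $\tM^F$.
\end{enumerate}

Choose $s$ so that $c$ lies in its series. Choose a primitive idempotent $e$ of $Z(\cO\bM^Fe_s)^{A_0}$ with $cU_\bP e\neq0$, and put $U=U_\bP e$. The blocks of $\tG^F$ covering $c$ differ by linear characters, and $\tG^F=\hat N\tM^F$. So by ($*$) the pair $(\bM,e)$ is determined by $c$ up to $\hat N$-conjugacy. Let $A$ be its stabilizer in $\Aut(\bG,F)$ and $G'$ its stabilizer in $G$. As $c$ is $G$-stable, $G=NG'$. Let $A_1/A_0$ be a Sylow $p$-subgroup of $A/A_0$.

\begin{lemma}\label{parabolic}
There is an $A_1$-stable parabolic subgroup with Levi complement $\bM$.
\end{lemma}

\begin{proof}
The group $A_0$ stabilizes every such subgroup. It suffices to treat one simple factor $\bG_j$ of $\bG$ from each $A_1$-orbit, together with its stabilizer in $A_1$. Put $\bM_j=\bM\cap\bG_j$. We may assume $\bM_j\neq\bG_j$. The stabilizer acts on the cocharacter lattice $\Lambda$ of $\bM_j/[\bM_j,\bM_j]$ through a $p$-group $\Pi$. We need a $\Pi$-invariant linear form on $\Lambda$ that is nonzero on the image of each coroot outside $\bM_j$. This is clear if $\Pi=1$.

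Represent the series by a pair $(\bS,\theta)$ with $\bS\leq\bM$, and regard $\theta$ as a $p'$-character of the cocharacter lattice of $\bS$. An element of $A_1$ that is inner on $\bG_j$ acts on $\Lambda$ as an element of the stabilizer of $\theta$ in the Weyl group. Modulo the Weyl group of $\bM_j$ this stabilizer is a $p'$-group, so the element acts trivially.

Hence if $\Pi\neq1$, then $\bG_j$ has a graph automorphism of order $p$. So $p=2$ and the type is $A_n$, $D_n$ or $E_6$, or $p=3$ and the type is $D_4$. In these cases the connected centralizer of a $p'$-element is a Levi subgroup, unless it has type $A_2^3$ in $E_6$ or $A_1^4$ in $D_4$. Those two would give $\bM_j=\bG_j$. Thus $\theta$ is trivial on the coroots of $\bM_j$ and on no other coroot of $\bG_j$. Since $\bG_j$ is simply connected, $\theta$ defines a $\Pi$-invariant character of $\Lambda$.

Let $\alpha^\vee$ be a coroot outside $\bM_j$. Then $\theta(\sum_{g\in\Pi}g\alpha^\vee)=\theta(\alpha^\vee)^{|\Pi|}\neq1$, so the sum is nonzero in $\Lambda$. A generic $\Pi$-invariant form therefore has the required property.
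\end{proof}

From now on $\bP$ is $A_1$-stable, so that $\hat N\rtimes A_1$ acts on $U$. We call this the geometric action.

\begin{lemma}\label{extend}
There is a central extension $\hat A$ of $A$ by a cyclic $p'$-group, split over $A_1$, such that the geometric action on $U$ extends to $\hat N\rtimes\hat A$, with the central subgroup acting faithfully by scalars.
\end{lemma}

\begin{proof}
An endomorphism of $U$ commuting with $\hat N\rtimes A_0$ induces a bimodule endomorphism of $\tilde Ue$. By (J1) this is right multiplication by an element of $Z(\cO\tM^Fe)$. It preserves the grading by $\tG^F/\hat N\cong\tM^F/\bM^F$, so that element lies in $\cO\bM^F$. Hence
$$\End_{\hat N\rtimes A_0}(U)=Z(\cO\bM^Fe)^{A_0}.$$
This is a commutative local ring. Its unit group is $k^\times\times(1+J)$, where $J$ is its radical, and $1+J$ is uniquely divisible by integers prime to $p$.

The conjugate of $U$ by $a\in A$ is $U_{a(\bP)}e$, which is isomorphic to $U$ by (J2). So the obstruction to extending $U$ lies in $H^2(A/A_0,k^\times)\times H^2(A/A_0,1+J)$. Its second component restricts to zero on the Sylow subgroup $A_1/A_0$, and so is zero. The first component defines $\hat A$, and we obtain an extension $\rho$ of $U$ to $\hat N\rtimes\hat A$.

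On $A_1$, the extension $\rho$ differs from the geometric action by a class $\xi\in H^1(A_1/A_0,1+J)$. Let $a\in A$. By (J2), the geometric actions defined by $\bP$ and $a(\bP)$ are isomorphic on $A_1\cap{}^aA_1$. So $\xi$ is a stable class, and is therefore the restriction of a class in $H^1(A/A_0,1+J)$. Twisting $\rho$ by that class proves the lemma.
\end{proof}

\begin{lemma}\label{endo}
$\End_\cO(U)$ is a $p$-permutation module for $\hat N\rtimes\hat A$.
\end{lemma}

\begin{proof}
It is enough to consider $\hat N\rtimes A_1$, which has index prime to $p$. Let $C$ be the $e$-part of Rickard's complex of $p$-permutation modules computing the cohomology of $Y_\bP$. Its Brauer quotient at a $p$-subgroup $R$ computes the $\Br_R(e)$-part of the cohomology of $Y_\bP^R$. By (J3) this is concentrated in at most one degree. So every Brauer quotient of $\End_\cO(C)$ has homology only in degree $0$. Such a complex is homotopy equivalent to its homology in degree $0$ (see~\cite[Section 7.11]{Li} and~\cite[Appendix]{BDR}). Hence $\End_\cO(U)$ is a direct summand of a term of $\End_\cO(C)$.
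\end{proof}

\begin{proof}[Proof of Proposition~\ref{isolated}]
Let $\hat G'$ be the pullback of $\hat A$ along $G'\to A$. Let $\hat e$ be the product of $e$ with the idempotent of the character by which the central subgroup acts. Write $U/Z_0$ for the coinvariants, and put
$$X=\cO G\otimes_{\cO N}U/Z_0,\qquad (g\otimes u)h=gh\otimes h^{-1}u\quad(h\in\hat G').$$
We claim that the resulting map
$$\Psi:\cO\hat G'\hat e\longrightarrow\End_{\cO G}(X)^{\mathrm{op}}$$
is an isomorphism. Both sides are graded by $G/N$, and the left side has units in every degree because $G=NG'$. So the claim is equivalent to its degree one part, which depends only on $N$. Since $U$ is projective over $\cO\hat N$, and $Z_0$ acts in the same way on both sides, we may also assume $Z_0=1$.

It is therefore enough to check the claim for $G=\tG^F$, where $X=\tilde Ue$. Let $b,b'$ be blocks of $\tM^F$ dividing $e$. By ($*$) we have $b\,\cO\hat G'\hat e\,b=\cO\tM^Fb$, which $\Psi$ maps isomorphically to $\End(\tilde Ub)^{\mathrm{op}}$ by (J1). If $b$ and $b'$ are conjugate in $\hat G'$, multiplication by a unit gives the same conclusion for $b\,\cO\hat G'\hat e\,b'$. If not, then this space and the corresponding space of homomorphisms are both zero, by ($*$). This proves the claim.

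The restriction of $\tilde Ue$ to $\hat N$ is a sum of copies of $U$. So $U$ is a progenerator for a sum of blocks of $\hat N$ that includes $c$, and $X$ is a progenerator for a sum of blocks of $G$ that includes $B$. Thus a summand of $X$ gives a Morita equivalence between $B$ and a block of $\hat G'$.

By Lemma~\ref{endo}, each indecomposable summand of $U$, as a module for $\hat N\rtimes\hat G'$, has an endopermutation source. The source has rank prime to $p$ and $U$ is projective over $\hat N$, so the vertex meets $\hat N$ trivially. Hence the summands of $U/Z_0$ also have endopermutation sources. So do those of $X$, which is induced from $N\rtimes\hat G'$ to $G\times\hat G'$. The equivalence is therefore basic.

If the block of $L$ is not isolated, then $\bM$ is a proper Levi subgroup. It is not normalized by $\hat N$, so $G'<G$. The preimage of $O_{p'}(Z(G))$ is central in $\hat G'$, since $Z(G)$ acts trivially on $N$. This contradicts minimality.
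\end{proof}

\section{Quasisimple groups}\label{qs}

From now on $p=2$.

\begin{proposition}\label{quasi}
Let $c$ be a non-nilpotent $S_4$-free block of a quasisimple group $L$, with maximal subpair $(Q,f)$. Put $Z=O_2(L)$. Assume that $O_{2'}(L)$ acts faithfully on $c$, and that $c$ is isolated if $L$ is a quotient of some $\bG^F$ in odd characteristic. Then one of the following holds:
\begin{enumerate}[(i)]
\item $L/Z(L)$ is a Bender group or $J_1$, and $Q$ is a Sylow subgroup;
\item $L={}^2G_2(q)$ and $c$ is principal, or $L=Co_3$ and $Q\cong C_2^3$;
\item $|Z|\leq2$ and $Q/Z\cong C_2\times C_2$. The stabilizer of $c$ in $\Out(L)$ is either trivial or abelian of twice odd order. In the second case its odd part consists of field automorphisms, and its involution is represented by an automorphism $\delta$ that fixes $(Q,f)$ and induces a transposition on $Q/Z$.
\end{enumerate}
\end{proposition}

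\begin{proof}
We may assume $Z=1$, as the bound on $|Z|$ in (iii) is read off from the Schur multipliers of the groups that arise.

\emph{Blocks with $Q$ Sylow and $\cF_c=\cF_Q(L)$.} Here $L$ has no section $S_4$. By Glauberman's theorem~\cite[Chapter II]{Gl}, $L/Z(L)$ is a Bender group, $J_1$, ${}^2G_2(q)$, or $PSL_2(q)$ with $q\equiv\pm3\pmod 8$. In the last case $q$ is not a square, $\Out(L)$ is the product of a cyclic group of odd order with the diagonal automorphism, and (iii) holds.

This case covers all principal blocks. By the Borel--Tits theorem and Lemma~\ref{char2}, it also covers all groups of Lie type in characteristic $2$. So we assume that $c$ is not principal.

\emph{Alternating groups.} A block of $A_n$ of weight $w$ has the fusion system of $A_{2w}$ (see~\cite[Section IV.7]{AKO}). So $w=2$, and the covering block of $S_n$ has defect group $D_8$. Thus (iii) holds.

\emph{Sporadic simple groups.} By~\cite{La}, $Q$ is cyclic, Klein four, dihedral or semidihedral, with two exceptions. One is the block of $Co_3$ in (ii). The other is a block of $Ly$ of defect $7$. It has a local block of weight $4$ in the involution centralizer $2.A_{11}$, and so involves $S_4$. Hence we may assume that $Q$ is a Klein four group. Among the groups with such a block, those with an outer automorphism are $M_{12}$, $J_2$, $HS$ and $Fi_{24}'$. In each of them the covering block of $L.2$ has defect group $D_8$ (see~\cite{atlas}), and (iii) holds.

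\emph{Exceptional and sporadic threefold covers.} We use the centralizers and character tables in~\cite{atlas} and~\cite[Table 5.3]{GLS}. For covers of $A_6$, $M_{22}$, $J_3$, $G_2(3)$ and $PSU_4(3)$, every involution centralizer in the simple group has characteristic $2$, and Lemma~\ref{char2} applies. There remain $A_7$, $McL$, $Suz$, $O'N$, $Fi_{22}$, $Fi_{24}'$ and $\Omega_7(3)$. For these the outer automorphism inverts $Z(L)$, so the stabilizer of $c$ in $\Out(L)$ is trivial.

A faithful block of non-maximal defect has defect at most $3$, and has five irreducible characters if its defect is $3$. In the latter case $Q\cong D_8$ unless $c$ is nilpotent. So only (iii) is possible. Suppose that $c$ has maximal defect. For $A_7$ we have $Q\cong D_8$. For $McL$ and $O'N$, the block of an involution centralizer covers a block of maximal defect of a cover of $A_8$ or $PSL_3(4)$, which involves $S_4$ by the first case. The other four groups have a $2$-central involution whose centralizer has characteristic $2$, and Lemma~\ref{char2} applies.

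\emph{Groups of Lie type in odd characteristic.} Non-principal blocks of ${}^2G_2(q)$ have cyclic defect groups. In classical types an isolated element of odd order is trivial, and the only unipotent block is the principal one~\cite[Theorem 21.14]{CE}. So $L$ is a quotient of $\bG^F$, of exceptional type. Choose $\varepsilon=\pm1$ with $4\mid q-\varepsilon$.

The isolated blocks are determined in~\cite{En} and~\cite[Theorem 1.2 and Sections 3--6]{KM}. Each has a cuspidal pair $(\bM,\lambda)$ with $\lambda$ of quasi-central defect. The block has a subpair on $T=Z(\bM)^F_2$, with centralizer $\bM^F$ and automizer the relative Weyl group $W(\bM,\lambda)$. We may therefore assume that $W(\bM,\lambda)$ does not contain $S_3$.

The non-principal unipotent blocks of positive defect occur in $E_7$ and $E_8$, and come from the characters $E_6[\theta^{\pm1}]$. In $E_8$ the relative Weyl group is $W(G_2)$, which contains $S_3$. In adjoint $E_7(q)$ the defect group is dihedral of order $2(q-\varepsilon)_2$, and $Q$ has index at most two in it. So $Q$ is a Klein four group, $q\equiv\pm3\pmod8$, and (iii) holds as for $PSL_2(q)$.

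For $s\neq1$, the group $C^\circ_{\bG^*}(s)$ has type $A_2$ in $G_2$, $A_2^2$ in $F_4$, $A_2^3$ in $E_6$, $A_5A_2$ in $E_7$, or $A_8$, $A_4^2$ or $E_6A_2$ in $E_8$.

Except for $E_6A_2$, the blocks in the series are conjugate under diagonal automorphisms. So it suffices to find one that involves $S_4$. The centralizer contains an $F$-stable product of subgroups of type $A_2$. Hence the series contains a pair $(\bS,\theta)$ whose stabilizer induces a copy of $S_3$ on $R=\bS^F_2$. The semisimple characters of $C^\circ_\bG(R)^F$ in the series of $(\bS,\theta)$ form one orbit, of odd length, under diagonal automorphisms. The action of $S_3$ commutes with this transitive action of an abelian group, so it is trivial. Thus $S_3$ fixes a block of $C_\bG(R)^F$ in that series. By~\cite[Theorem 4.14]{BDR} this gives a subpair for a block of $\bG^F$ in the series of $s$, as required.

For $E_6A_2$, the tables leave only the blocks with $\bM$ of type $E_7$ and $|W(\bM,\lambda)|=2$. Here $T$ is cyclic of order $(q-\varepsilon)_2$ and is normal of index $4$ in $Q$. Let $x$ be its involution, so that $C_L(x)=(E_7(q)\circ SL_2(q)).2$. Since $\lambda$ has quasi-central defect, $Q\cap E_7(q)=\langle x\rangle$. Comparing orders, $Q/\langle x\rangle$ is a Sylow subgroup of $C_L(x)/E_7(q)\cong PGL_2(q)$, and $Q\cap SL_2(q)$ is a Sylow subgroup of $SL_2(q)$. So the local block at $x$ covers the principal block of $SL_2(q)$, and is not nilpotent by Lemma~\ref{normal}(b). As $Q/\langle x\rangle$ is nonabelian dihedral, $c$ involves $S_4$.
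\end{proof}

\section{Reductions and proof of Theorem~\ref{main}}\label{proofs}

We need to lift the classification of Klein four blocks through a central extension. Source algebras of central extensions are studied in general in~\cite{Pu}. We give a direct argument for our case.

\begin{lemma}\label{lift}
Let $c$ be a non-nilpotent block of a finite group $L$ with defect group $Q$. Let $Z\leq Z(L)$ have order at most $2$, with $Q/Z\cong C_2\times C_2$. Then there is a group $L'$ with Sylow subgroup $Q$, with $Z$ central and $L'/Z\cong A_4$ or $A_5$, such that $c$ is Morita equivalent to the principal block of $L'$ by a trivial source bimodule with vertex $\Delta Q$.
\end{lemma}

\begin{proof}
For $Z=1$ this is~\cite[Theorem 1.1]{CEKL}. Let $|Z|=2$, and write bars for quotients by $Z$. Let $(Q,f)$ be a maximal $c$-subpair. As $Q$ has an automorphism of order $3$, it is $Q_8$ or $C_2^3$. So we can choose $L'$ over the group $\bar L'$ given by~\cite{CEKL}, with the identifications of Sylow subgroups compatible and the fusion systems on $Q$ equal.

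There are three indecomposable trivial source bimodules $U$ with vertex $\Delta Q$ and $fU(\Delta Q)\neq0$. They correspond to the three extensions of the simple module of $f$ to $N_L(Q,f)$. The same is true for the quotient groups. We show that each $\bar U=U\otimes_{\cO Z}\cO$ is indecomposable. Then one of them is the Morita bimodule of~\cite{CEKL}, and Nakayama's lemma shows that $U$ gives a Morita equivalence.

Regard $U$ as a module for $(L\times L')/\Delta Z$. This is a central extension of $\bar L\times\bar L'$ by $Z$, and $U$ is free over $Z$. For $\bar D\leq\Delta\bar Q$, inspection of a permutation basis gives
$$\bar U(\bar D)=\bigoplus_D\overline{U(D)},$$
where $D$ runs over the complements to $Z$ in the preimage of $\bar D$. The summands of $\bar U$ with vertex $\bar D$ correspond to the projective summands of $\bar U(\bar D)$ as a module for $N(\bar D)/\bar D$.

If $|\bar D|\leq2$ there are at most two complements, and their common stabilizer is normal in $N(\bar D)$. A projective summand would therefore give one of some $\overline{U(D)}$. This lifts to a projective summand of $U(D)$, since $U(D)$ is free over $Z$. That is impossible, as $U$ has a larger vertex.

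Let $\bar D=\Delta\bar Q$, and let $\bar f$ be the block of $C_{\bar L}(\bar Q)$ corresponding to $f$. Consider the pairs $(D,f_1)$ with $f_1U(D)\neq0$ and $f_1$ lying under $\bar f$. Because the fusion systems agree, they form a single orbit under $C_{\bar L}(\bar Q)$. The stabilizer is $C_L(Q)/Z$, which is normal of $2$-power index. So $\bar f\bar U(\bar D)$ is induced from the indecomposable left module $\overline{fU(\Delta Q)}$, and is indecomposable by Green's theorem. Hence $\bar U$ has exactly one summand.
\end{proof}

We prove Theorem~\ref{main} in a series of steps. Let $(G,B)$ be a minimal pair with $B$ $S_4$-free. Part (i) of the theorem holds by (R2).

\begin{step}\label{s1}
The block $c$ covered in each component $L$ of $G$ is as in Proposition~\ref{quasi}. In cases (ii) and (iii), the pairing $\pi$ at a maximal $c$-subpair is trivial.
\end{step}

\begin{proof}
The first statement follows from minimality, Lemma~\ref{normal}(c) and Proposition~\ref{isolated}. The pairing is trivial if $c$ is principal or has trivial stabilizer in $\Out(L)$. Otherwise we have the automorphism $\delta$, and $\pi(\delta(n),\delta a\delta^{-1})=\pi(n,a)$. Now $\delta a\delta^{-1}$ differs from $a$ by an inner automorphism, while $\delta$ inverts the inertial quotient $C_3$. So the character $\pi(-,a)$ of $C_3$ equals its inverse, and is trivial.
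\end{proof}

Until Step~\ref{s4} is complete, $L$ is a component in case (ii) or (iii) with $L/Z(L)\not\cong A_5$, and $N$ is the product of its $m$ conjugates.

\begin{step}\label{s2}
$N_G(L)$ induces a subgroup of odd order of $\Out(L)$.
\end{step}

\begin{proof}
This is clear in case (ii). Let $(Q,f)$ be a maximal subpair for the block of $N$ covered by $B$, with $Q=P\cap N$. Elements of $C_G(Q)$ normalize each conjugate of $L$. So the pairing for $N$ with $C_G(Q,f)$ is the product of the pairings for these conjugates, and is trivial by Step~\ref{s1}.

By the Frattini argument $H=NC_G(Q,f)$ is normal in $G$, and $C_H(Q)=C_G(Q,f)$. The block $e_Q$ is induced from a block $e$ of $C_H(Q)$ covering $f$. Let $g\in N_G(Q,f)$. By (R1), $(Q,e)$ and $(Q,e^g)$ are subpairs for the same block of $H$. The defect groups of that block meet $N$ in conjugates of $Q$, so the two subpairs are conjugate under $N_H(Q,f)=N_N(Q,f)C_G(Q,f)$. By Lemma~\ref{normal}(a) this group fixes $e$. Hence $N_G(Q,f)$ fixes $e_Q$.

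If $N_G(L)$ induced $\delta$, then, as $G=NN_G(Q,f)$, the normalizer of $L$ in $N_G(Q,f)$ would induce $S_3$ on $(Q\cap L)/O_2(L)$. Then $B$ would involve $S_4$.
\end{proof}

So $N_G(L)$ acts on $L$ through $\Inn(L)\rtimes\Phi$, where $\Phi$ is a cyclic group of odd order fixing $c$. It consists of field automorphisms, or is trivial, and it centralizes $Z(L)$.

\begin{step}\label{s3}
There is a group $L'$ with $|L'|<|L|$ and $Z(L)\leq Z(L')$, and a trivial source $\cO[(L\rtimes\Phi)\times L']$-module $U$, which gives a Morita equivalence between $c$ and a block of $L'$. The two actions of $Z(L)$ on this bimodule agree.
\end{step}

\begin{proof}
Let $(Q,f)$ now be a maximal $c$-subpair. In case (iii) take $L'$ and $U$ from Lemma~\ref{lift}, adjoining $O_{2'}(L)$ to $L'$ as a direct factor. In case (ii) take $L'=SL_2(8)\rtimes C_3$. By~\cite[Theorem 1.5]{KMN}, its principal block is source algebra equivalent to $c$, which gives $U$ with vertex $\Delta Q$.

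Let $a\in\Phi$. After composing with an inner automorphism, $a$ fixes $(Q,f)$. In each case $\Aut_{\cF_c}(Q)$ has index at most two in its normalizer in $\Aut(Q)$, so we may assume that $a$ centralizes $Q$. The module $U$ is determined by the simple quotient of $fU(\Delta Q)$, which extends the simple module of $f$. Twisting $U$ by $a$ tensors this extension with $\pi(-,a)^{\pm1}$, which is trivial. So $U$ is $\Phi$-stable. Its endomorphism ring $Z(c)$ is commutative and local, and $\Phi$ is cyclic of odd order. Hence $U$ extends to $(L\rtimes\Phi)\times L'$, and the extension has trivial source.
\end{proof}

\begin{step}\label{s4}
Every component of $G$ is in case (i) of Proposition~\ref{quasi}.
\end{step}

\begin{proof}
If $L/Z(L)\cong A_5$, then a non-nilpotent block is in case (i). So suppose that $L$ is as above. Write $N=L^m/Z_0$. A transversal for $N_G(L)$ gives a homomorphism $G\to(\Inn(L)\rtimes\Phi)\wr S_m$. Let $G_0$ be the preimage of $\Phi\wr S_m$. Then $G=NG_0$ and $N\cap G_0=Z(N)$. Let $G_0$ act on $N'=(L')^m/Z_0$ by permuting the factors, and put
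$$G'=(N'\rtimes G_0)/\{(z,z^{-1}):z\in Z(N)\}.$$
Then $G'/N'\cong G/N$.

The wreath product $((L\rtimes\Phi)\times L')\wr S_m$ acts on $U^{\otimes m}$. So $U^{\otimes m}/Z_0$ is a $2$-permutation module for $((N\times N')\rtimes G_0)/Z(N)$, which is the fibre product of $G$ and $G'$ over $G/N$. It gives a Morita equivalence between blocks of $N$ and $N'$. By~\cite[Theorem 3.4]{Ma}, its induction to $G\times G'$ gives a Morita equivalence between the sums of the blocks covering these. The induced module is again a $2$-permutation module, so $B$ is basic Morita equivalent to a block of $G'$. But $|G'|<|G|$, and $O_{2'}(Z(G))$ embeds in $Z(G')$. This contradicts minimality.
\end{proof}

\begin{step}\label{s5}
Theorem~\ref{main} holds.
\end{step}

\begin{proof}
Part (ii) is Step~\ref{s4}. It also shows that $Q=P\cap F^*(G)$ is a Sylow subgroup of $F^*(G)$. So $G=E(G)N_G(Q)$ by the Frattini argument.

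An element of odd order in $C_G(Q)$ normalizes each component. A Bender group, or $J_1$, has no nontrivial automorphism of odd order centralizing a Sylow $2$-subgroup. So the element centralizes $F^*(G)$ and lies in $O_{2'}(G)$. Hence $N_G(Q)/O_{2'}(G)$ has characteristic $2$, and $N_G(Q)$ has just one block over each character of $O_{2'}(G)$. It follows that $P$ is a Sylow subgroup of $G$ and that $N_\cF(Q)=\cF_P(N_G(Q))$.

In each component the Sylow normalizer controls fusion. So $Q=O_2(\cF_Q(F^*(G)))$, and $Q$ is normal in $\cF_P(G)$. Therefore
$$\cF\subseteq\cF_P(G)=\cF_P(N_G(Q))\subseteq\cF,$$
and $N_G(Q)/O_{2'}(G)$ is the model of $\cF$.

Let $x\in O_2(N_G(Q))$ and let $L$ be a component. Then $[N_L(Q),x]\leq Q$. So $x$ normalizes $L$ and centralizes $N_L(Q)/(Q\cap L)$. An outer automorphism of $2$-power order of a Bender group acts nontrivially on the maximal torus of a Borel subgroup, and $\Out(J_1)=1$. So $x$ acts on $L$ as an element of $Q$, and $x\in QC_G(E(G))$. Since $C_G(E(G))$ normalizes $Q$, its intersection with $O_2(N_G(Q))$ lies in $O_2(G)$. Hence $Q=O_2(N_G(Q))=O_2(\cF)$.

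Finally, the order of $F^*(G/O_{2'}(G))$ is bounded in terms of $|Q|$, and hence so is that of $G/O_{2'}(G)$. By (i), $O_{2'}(G)$ is a quotient of the Schur multiplier of this group.
\end{proof}

If $B$ is controlled then $Q=P$. So $F^*(G)$ has odd index and $O^{2'}(G)=O_2(G)E(G)$, and Corollary~\ref{controlled} follows. As an illustration we have:

\begin{corollary}
Let $P$ be an extraspecial $2$-group other than $D_8$. Every block with defect group $P$ is basic Morita equivalent to a block of maximal defect of a group $G$ for which $O^{2'}(G)$ is a central product of a $2$-group and copies of $SL_2(5)$.
\end{corollary}

\begin{proof}
The group $P$ is resistant~\cite{St}, so Corollary~\ref{controlled} applies. For a component $L$ we have $Z(P\cap L)\leq Z(P)$, which has order $2$. So $O_2(L)=Z(P)$, and $L/Z(L)$ has abelian Sylow $2$-subgroups. Among the covers of the groups listed, only $SL_2(5)$ has these properties.
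\end{proof}

\section{Irreducible characters}\label{chars}

Write $k(B)$ and $l(B)$ for the numbers of irreducible ordinary and Brauer characters of $B$. Brauer's $k(B)$ conjecture states that $k(B)\leq|P|$. The conjecture of Eaton and Moret\'o~\cite{EM} states that the least positive height in $B$ is the least positive $h$ such that $P$ has an irreducible character of degree $p^h$.

\begin{proposition}\label{characters}
Let $B$ be a controlled $2$-block with defect group $P$, and let $b$ be its Brauer correspondent in the normalizer of $P$.
\begin{enumerate}[(a)]
\item $l(B)=l(b)$ and $k(B)=k(b)\leq|P|$.
\item $B$ has an irreducible character of height $h$ if and only if $P$ has an irreducible character of degree $2^h$.
\end{enumerate}
\end{proposition}

\begin{proof}
Basic Morita equivalence preserves heights, and $b$ is determined up to Morita equivalence by the inertial quotient and the K\"ulshammer--Puig class. So we may take $B$ to be a block of a group $G$ as in Theorem~\ref{main}, with $Q=P$. Put $N=F^*(G)$. Then $B$ is the only block covering a block $c$ of $N$ of maximal defect.

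(a) First suppose that no component is $J_1$. For a cover of a Bender group, taking fixed points under a Sylow $2$-subgroup gives a bijection from the simple modules other than the Steinberg module to the simple modules of the Borel subgroup. So $S\mapsto S^P$ is an $N_G(P)$-equivariant bijection from the simple $c$-modules to the simple $N_N(P)$-modules with the same central character. A projective extension of $S$ to its stabilizer restricts to a projective extension of $S^P$ with the same cocycle. Clifford theory gives $l(B)=l(b)$.

The product of the components $J_1$ has a complement in $G$ that permutes the factors. The principal blocks of $J_1$ and of its Sylow normalizer each have five simple modules. Tensor products of these extend to their stabilizers by permuting the factors. So any bijection between the two sets of five extends the argument to the general case.

Now let $x\in P$ be fully centralized. The local blocks of $B$ and $b$ at $x$ are controlled, with the same defect group $C_P(x)$ and the same inertial quotient. Their K\"ulshammer--Puig classes are both obtained by restricting that of $B$~\cite[Section 8.14]{Li}. By what we have just proved, they have the same number of simple modules. Summing over the conjugacy classes of subsections gives $k(B)=k(b)$. Finally $b$ is Morita equivalent to a block of a solvable group, so $k(b)\leq|P|$ by~\cite{Gk}.

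(b) As $[G:N]$ is odd, the same heights occur in $B$ and in $c$. The groups $N$ and $P$ are central products in the same way. So it suffices to compare, for each component $L$ and each character $\nu$ of $O_2(L)$, the $2$-parts of the degrees over $\nu$ in the block of $L$ with the degrees in $\Irr(P\cap L\mid\nu)$.

For $\nu=1$ both sets are $\{1\}$ for $SL_2(2^n)$ and $J_1$, and $\{1,2^n\}$ for ${}^2B_2(2^{2n+1})$ and for the covers of $PSU_3(2^n)$. For $\nu\neq1$ both are $\{2\}$ for $SL_2(5)$ and $\{8\}$ for the covers of ${}^2B_2(8)$.
\end{proof}

Thus Brauer's $k(B)$ conjecture, Alperin's weight conjecture and the Eaton--Moret\'o conjecture hold for every controlled $2$-block.

\end{document}
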